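# No invariant line fields on Julia sets, and the density of hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational map carries no invariant line field on its Julia set unless it is a flexible Lattès map. By work of Mañé–Sad–Sullivan and McMullen–Sullivan, hyperbolic maps are therefore dense among rational maps, and among complex polynomials, of each degree. The proof uses neither renormalization nor a priori bounds. It rests on the fact that $f^n$ has only $O(n)$ critical values.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. An *invariant line field on $J$* is a measurable Beltrami differential $\mu$ with $f^*\mu=\mu$ almost everywhere, such that $|\mu|=1$ on a subset of $J$ of positive area and $\mu=0$ elsewhere. Flexible Lattès maps, those double covered by an integral torus endomorphism, carry such a field. We prove the conjecture [MSS, Mc, McS] that there are no other examples.

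**Theorem.** *A rational map of degree at least two that carries an invariant line field on its Julia set is a flexible Lattès map.*

**Corollary.** *For each $d\ge2$, hyperbolic maps are dense among rational maps of degree $d$ and among complex polynomials of degree $d$. In particular, every interior component of the Mandelbrot set is hyperbolic.*

We make no claim about local connectivity of the Mandelbrot set.

### Previous results

Both statements were open even for $z^2+c$; see [D, Lim]. Absence of line fields was known in several cases:

- quadratic polynomials that are not infinitely renormalizable (Yoccoz; see [H, Mc]), with extensions to higher degree in [AKLS, KS];
- robust infinitely renormalizable quadratic polynomials, including all real ones [Mc], and classes with a priori bounds due to Kahn, Lyubich and Dudko (see [D]);
- large classes of real rational maps [Sh];
- Cantor Julia sets [YZ], and the conical part of the Julia set of any non-Lattès map (see [MR]).

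Density of hyperbolicity was known in real one-dimensional dynamics [GS, Ly, KSS].

Ye [Ye] recently reproved Sullivan's no-wandering-domain theorem from the principle that the critical values cost a bounded amount of hyperbolic area. Lim [Lim], motivated by the line field conjecture, used this principle to constrain Lebesgue measure on Julia sets. Their work is our starting point. We use a counting form of the principle: among $T$ essentially different small disks, most see only a countable limit set of the critical values of $f^{O(T)}$.

### Outline

As in [Mc, Sh], we rescale iterates at places where $\mu$ is almost constant. Sections 2 and 3 show that the rescaled iterates have entire limits whenever the counting principle applies. It fails to apply only if some iterate is almost the identity on a small disk. Sections 4 and 5 exclude this. The limits are then exponentials or cosines, which Section 6 shows to be impossible.

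Lemma 5 is a variant of a lemma of Benjamini and Schramm [BS]. Lemma 4 uses the argument of Radó's theorem, and Lemma 9 uses the Wiman–Valiron method.

### Results used

Besides classical function theory and the finiteness of the number of attracting cycles, we use the following.

**(F1)** [Mc, Lemma 3.16] If an invariant line field is, on a nonempty open subset of $J$, the image of a constant line field under a conformal map, then $f$ is a flexible Lattès map.

**(F2)** [McS, §6] The invariant Beltrami differentials supported on $J$ form a finite-dimensional space.

**(F3)** [N] Let $\phi$ be meromorphic on a disk of radius $r$, with Schwarzian derivative $S\phi$. If $|S\phi|\le2/r^2$ throughout, then $\phi$ is univalent. If $\phi$ is univalent, then $|S\phi|\le6/r^2$ at the centre.

*Proof of the Corollary from the Theorem.* For rational maps this implication is [McS, §9]. By [McS, §7], a dense set of polynomials of degree $d$ are quasiconformally conjugate to all nearby polynomials. Their Teichmüller spaces have dimension at least $d-1$. In the absence of Herman rings and line fields, this dimension is at most the number of acyclic critical points in the Fatou set minus the number of parabolic cycles [McS, §6]. So all critical points lie in the Fatou set and no cycle is parabolic. Such a polynomial is hyperbolic. ∎

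From now on, **$f$ is not a flexible Lattès map and $\mu$ is an invariant line field on $J$.** We derive a contradiction.

## 2. Rescaling limits

Write $D(a,r)$ for Euclidean disks and $D(r)=D(0,r)$. Write $B(w,r)$ for chordal disks on the sphere of diameter $1$. The set
$$P_n=\{f^k(c): c\text{ critical},\ 1\le k\le n\}$$
contains the critical values of $f^n$, and $|P_n|\le2dn$.

A *chart* is a map $\chi(x)=\mathcal R(rx)$, where $r>0$ and $\mathcal R$ is a rotation of the sphere. It has *centre* $\chi(0)$ and *scale* $r$. A disk thus determines a chart up to rotation. A *frame* is a sequence of charts whose scales tend to zero.

Times, points and charts may all depend on the sequence index $i$, which we suppress. Limits and the symbols $o,O$ refer to $i\to\infty$. Assertions are meant for large $i$, and we pass to subsequences freely. An estimate proved for every choice of a time $k(i)$ in a given range holds uniformly over that range.

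We say that $f^n$ *converges to $F$ on $V\subset\mathbb C$, from $\chi$ to $\psi$*, if $\psi^{-1}f^n\chi\to F$ locally uniformly on $V$, with $F$ holomorphic. We say that $f^n$ *has a limit on $V$* if this holds for some frame $\psi$ and some **nonconstant** $F$. When $\chi$ is understood, we use it as a coordinate, and $f^n\to F$ means convergence from $\chi$ to $\chi$.

We need two elementary facts.

**(2.1)** Forward images of disks of a fixed radius centred on $J$ have diameters bounded below. Hence, if $f^n\chi$ is normal on an open set, so is $f^k\chi$ for any $k\le n$. Indeed, by Montel's theorem, the image under $f^k\chi$ of any neighbourhood of a point of non-normality infinitely often covers one of three fixed disjoint closed disks centred on $J$.

**(2.2)** A sequence of meromorphic functions of locally bounded valence has a subsequence that is normal off a discrete set. Suppose the functions are eventually holomorphic on each compact set, and map a fixed small closed disk to sets of diameter $1$ containing $0$. Then the maximum principle gives a nonconstant holomorphic limit on the whole domain.

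**Lemma 1.** *Suppose $f^n$ has a limit $F$, from $\chi$ to $\psi$, on a domain containing a limit point of $\chi^{-1}J$. Let $W$ be the largest domain containing it on which the convergence holds. Then $W$ is simply connected, and $f^k$ has a limit on $W$ for every $k\le n$.*

*Proof.* By (2.1), $f^k\chi$ is normal on $W$ and has only constant limits. So the images of each compact subset of $W$ have diameter $o(1)$, uniformly in $k\le n$.

Let $\gamma\subset W$ be a Jordan curve bounding $U\subset\mathbb C$. If $f^k\chi(U)$ is small, then $f^{k+1}\chi(U)$ lies in a small spherical cap. By the maximum principle its diameter is at most twice that of $f^{k+1}\chi(\gamma)$. By induction, $f^n\chi(U)$ has diameter $o(1)$. Thus $\psi^{-1}f^n\chi$ has no pole in $U$ and converges there, so $U\subset W$.

Finally, $f^k$ has locally bounded valence on $W$ because $f^n$ does. Apply (2.2). ∎

**Lemma 2.** *In Lemma 1, let $\Sigma\subset\mathbb C$ be a closed countable set containing all finite limit points of $\psi^{-1}P_n$. Then $F:W\setminus F^{-1}\Sigma\to\mathbb C\setminus\Sigma$ is a covering.*

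*Proof.* Let $U\Subset\mathbb C\setminus\Sigma$ be a disk containing a value $F(x)$. By Hurwitz's theorem $F'(x)\ne0$. The corresponding inverse branches of $\psi^{-1}f^n\chi$ are univalent on $U$ and converge near $F(x)$. They therefore converge on $U$ to a univalent meromorphic function $g$, and $g(U)\cap\mathbb C\subset W$. If $g$ had a pole, Lemma 1 would give $W=\mathbb C$ with $F$ bounded. So $g(U)\subset W$, and $U$ is evenly covered. ∎

A frame $\chi$ is *flat* if $\chi^*\mu$ tends in $L^1_{\rm loc}(\mathbb C)$ to a constant of modulus one. Every point of $\mathbb C$ is then a limit of points of $\chi^{-1}J$. A map $\lambda x+\beta$ with $\lambda\in\mathbb R\setminus\{0\}$ and $\beta\in\mathbb C$ is called *real-affine*.

**Lemma 3.** *Let $\chi$ be flat.*

(a) *If $f^n$ has locally bounded valence on a disk or on $\mathbb C$, it has a limit there. In particular, if $f^n$ is univalent on every fixed disk, it has an affine limit on $\mathbb C$.*

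(b) *Let $F,G$ be local limits of $f^m,f^n$ from $\chi$ to a common frame. Every local conformal map $\sigma$ with $G\circ\sigma=F$ is real-affine. In particular, nonconstant limits from $\chi$ to $\chi$ are real-affine.*

(c) *Suppose $f^p\to x+\beta$ on $\mathbb C$ with $\beta\ne0$. If $f^k$ is univalent on every fixed disk and sends some bounded sequence to a bounded sequence, then $f^k$ tends to a translation on $\mathbb C$.*

*Proof.* (a) Arrange that $f^n\chi$ is normal off a discrete set. Take a relatively compact disk $U$ whose boundary avoids this set. Suppose that $\operatorname{diam}f^k\chi(U)\ge\eta$ for some $k\le n$, with $\eta$ small and fixed, and take the first such $k$. Then $f^k\chi$ is normal on $U$ because its image is still small, and normal near $\partial U$ by (2.1). It therefore converges to a nonconstant map into the sphere. By invariance, $\mu$ is locally the conformal image of a constant field, contradicting (F1). So $\operatorname{diam}f^n\chi(U)\to0$, and (2.2) applies.

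(b) Away from critical points, $\sigma$ is a limit of conformal maps preserving $\chi^*\mu$. It preserves a constant line field, so $\sigma'$ is real and hence constant.

(c) By (a), $f^k$ has an affine limit. If $f^k(u)=u'$, then $f^k(f^pu)=f^pu'$. So we may take $\chi$ as the target frame, and the limit has derivative $1$. ∎

**Lemma 4 (extension).** *Let $\chi$ be flat, let $V$ be a disk or $\mathbb C$, and let $m\le n$. Suppose $f^m$ has a limit on $V$, and $f^n$ has a limit from $\chi$ to $\psi$ on some smaller disk. If the finite limit points of $\psi^{-1}P_{n-m}$ form a countable set $\Sigma$, then $f^n$ converges from $\chi$ to $\psi$ on all of $V$.*

*Proof.* Let $A$ be the limit of $f^m$. On the $A$-image of a small disk, $f^{n-m}$ has a limit $G$ with target frame $\psi$. Its maximal domain $W$ is simply connected, and $G$ is a covering over $\mathbb C\setminus\Sigma$. On $A^{-1}W$, the maps $f^n$ converge to $F=G\circ A$. Let $U$ be the component of $A^{-1}W$ containing the small disk, and suppose $U\ne V$.

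The set $\partial U\cap V$ is not polar. Otherwise $V\setminus U$ would be polar, and so would the nonempty set $A(V)\setminus W$. This is impossible because $\widehat{\mathbb C}\setminus W$ is a nondegenerate continuum.

It follows that there are points $x_j\in U$ with
$$x_j\to a\in\partial U\cap V,\qquad A'(a)\ne0,\qquad F(x_j)\to w\in\mathbb C\setminus\Sigma$$
as $j\to\infty$. If not, choose a function $u\not\equiv-\infty$, subharmonic on the sphere minus one point, that equals $-\infty$ on the countable set $\Sigma\cup\{\infty\}$. Extended by $-\infty$ off $U$, the function $u\circ F$ would be subharmonic near every point of $\partial U\cap V$ where $A'\ne0$. This would make $\partial U\cap V$ polar.

Let $\pi:Y\to\mathbb C\setminus\Sigma$ be the universal cover, based over $w$. The branch of $G^{-1}$ taking $F(x_j)$ to $A(x_j)$ continues to a map $g_j:Y\to W$ with $G\circ g_j=\pi$. Since $W$ is hyperbolic and $A(a)\in\partial W$, we have $g_j\to A(a)$ locally uniformly. Using the local inverse of $A$ at $a$, we can thus define $\zeta_j=A^{-1}g_j$ on any compact subset of $Y$ for large $j$. Since $\zeta_j\to a$,
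$$F'(x_j)\to\infty.\tag{2.3}$$

By Lemma 3(b), the maps $\zeta_j$ and their compositions with deck transformations all differ by real-affine maps. Hence $\zeta_j=\sigma_j\circ\zeta$, where the $\sigma_j$ are real-affine and $\zeta:Y\to\mathbb C$ is locally univalent with real-affine monodromy group $\Gamma$. If $\zeta(s)=\zeta(t)$, then $g_j(s)=g_j(t)$, so $\pi(s)=\pi(t)$. Therefore $\pi=H\circ\zeta$ for a locally injective holomorphic function $H$ on $\zeta(Y)$, whose fibres are the $\Gamma$-orbits. In particular $\Gamma$ is discrete.

There are two possibilities. Either $\Gamma$ consists of maps $\pm x+\beta$, or it has a common fixed point $x_0\notin\zeta(Y)$ and $(\mathbb C\setminus\{x_0\})/\Gamma$ is a torus. In both cases $H^{-1}$ embeds $\mathbb C\setminus\Sigma$ in the compactified quotient. Closed countable sets are removable for such embeddings, so the embedding extends to an isomorphism from the sphere. This excludes the torus and shows that $H$ extends meromorphically to $\mathbb C$.

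For one fixed large $j$ we have $F=H\circ\sigma_j^{-1}$ near $x_j$, hence on $U$. So $F$ extends holomorphically across $a$, with value $w$. This contradicts (2.3). ∎

## 3. Counting critical values

Two disks are *neighbours* if their radii differ by a factor of at most $2$ and the distance between their centres is at most the larger radius. An indexed family of disks has *multiplicity at most $m$* if each member has at most $m$ neighbours in it.

A finite set $P$ *$(A,M)$-splits* $B(w,r)$ if $B(w,Ar)$ contains two subsets of $P$, each with at least $M\ge1$ points, at distance at least $r/A$ from each other.

**Lemma 5.** *In a family of multiplicity at most $m$, at most $C(A)\,m|P|/M$ disks are $(A,M)$-split by $P$.*

*Proof.* Choose finitely many dyadic systems in $\mathbb R^3$ such that every ball lies in a cube of comparable size from one of them. Enclose $B(w,Ar)$ in such a cube, and subdivide it into at most $C_1(A)$ dyadic cubes of diameter less than $r/A$.

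If the disk is split, two distinct small cubes each contain at least $M'=M/C_1(A)$ points of $P$. Their smallest common ancestor is a branching vertex in the forest of cubes containing at least $M'$ points. This forest has at most $|P|/M'$ branching vertices. Each vertex arises from at most $C_2(A)m$ disks. ∎

**Lemma 6.** *For each $i$, take a family of $T\ge1$ disks, with bounded multiplicity and radii tending uniformly to zero. Take also sets $S_1\subset S_2\subset\cdots$ with $|S_m|=O(T)$ for each fixed $m$. One can choose a disk from each family so that, in the resulting frame, the finite limit points of each $S_m$ form a countable set.*

*Proof.* By Lemma 5, choose $M_m$ so that at most a proportion $2^{-m-1}$ of the disks are $(m,M_m)$-split by $S_m$. Choose a disk that is split in this way for no $m\le m(i)$, where $m(i)\to\infty$ slowly.

Pass to a subsequence along which each rescaled $S_m$ has a Hausdorff limit. If one of these limits had two accumulation points in $\mathbb C$, then for some fixed large $m$ the chosen disk would eventually be $(m,M_m)$-split by $S_m$. So each limit is countable. ∎

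Given a chart $\chi$, its *$k$-th image disk* is
$$B\bigl(f^k\chi(0),\ \operatorname{diam}f^k\chi(D(1/4))\bigr).$$
The compactness in Lemma 3(a) gives the following pigeonhole principle.

**(3.1)** Let $\chi$ be flat, and let $f^k$ have uniformly bounded valence on a disk $V\supset D(1/2)$ for all $k$ in some set of times. If the corresponding image disks have unbounded multiplicity, there are $k<l$ in that set such that $f^k$ and $f^l$ have the same limit on $V$ in the same target frame.

For $h=f^p$ and $w\in J$, let $R(w)\le1/2$ be the largest radius such that $h$ maps $B(w,R(w))$ univalently into $B(w,1/2)$.

**Lemma 7.** *There is $A=A(f)$ with the following property. If*
$$\operatorname{dist}(w,h(w))\le R(w)\le1/A,\qquad 1/2\le\|h'(w)\|\le2,$$
*then $P_{2p}$ $(A,1)$-splits $B(w,R(w))$.*

*Proof.* Take counterexamples with $A\to\infty$, and use the frame given by $B(w,R(w))$. By Koebe's theorem, $h\to F$ on the unit disk, with $F$ univalent. The limit of $P_{2p}$ has at most one finite point $v$. By Lemma 2 and the classification of coverings of $\mathbb C^*$, the maximal domain of $F$ is $\mathbb C$, and $F$ is affine, or $v+c(x-a)^e$ with $e\ge2$, or $v+\exp(ax+b)$.

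The affine case contradicts the maximality of $R(w)$. In the other cases, Lemma 2 shows that $v$ is a limit of points of $P_p$. Since $h(P_p)\subset P_{2p}$, we get $F(v)=v$, so $F=v+c(x-v)^e$. Then $f$ has attracting periodic points arbitrarily close to $J$, which is impossible. ∎

## 4. A translation forces an iterate close to the identity

**Proposition 8.** *Let $\chi$ be flat, and suppose $f^p\to x+1$ on $\mathbb C$. Then there are times $q\ge1$ with $f^q\to\mathrm{id}$ on $\mathbb C$.*

*Proof.* Otherwise there are $K>0$ and $\delta\in(0,1)$ such that
$$\text{no }q\ge1\text{ satisfies }|f^q(x)-x|\le\delta\text{ on }D(K).\tag{4.1}$$
Write $h=f^p$ on the sphere and $\tau=\chi^{-1}h\chi$. Let $\tau^{-1}$ denote the inverse branch close to $x-1$.

Fix $L\ge\max(K,100)$ large enough for the Koebe estimates below. Put $D_j=D(3jL)$. Let $n_j$ be the last time at which $f^n$ is univalent on $D_j$, and let $t(x)$ be the last such time for $D(x,L)$. These are finite because the disks meet $J$. In this proof, the indices $j$ do not depend on $i$.

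### Step 1. Two injectivity statements

**(a)** *If $f^k$ has a limit on $D(\rho+10)$ that is injective on some disk of radius $2$, then $f^k$ is injective on $D(\rho)$.*

Otherwise let $l\le k$ be the first time at which $f^l(u)=f^l(v)$ for distinct $u,v\in D(\rho)$. Let $F_0,F_1$ be limits of $f^{l-1},f^l$ on $D(\rho+10)$. Both are injective on the disk of radius $2$.

Consider a local relation $F_1\circ\sigma=F_1$ within $D(\rho+2)$. The map $\sigma$ is real-affine, and after inverting it we may assume that its multiplier satisfies $|\lambda|\le1$. Commutation with $f^p$ and analytic continuation give, respectively,
$$F_1(\sigma x+1)=F_1(x+1),\qquad F_1(x+1)=F_1(\sigma x+\lambda).$$
Thus $F_1$ has period $1-\lambda$. Since $|1-\lambda|\le2$, injectivity forces $\lambda=1$. So all such relations are translations. In particular, $F_1$ has no critical point in $D(\rho+2)$.

The points $u,v$ therefore have distinct limits $u_\infty,v_\infty$. We have $f^{l-1}(\tau u)=f^{l-1}(\tau v)$, so $F_0(u_\infty+1)=F_0(v_\infty+1)$. The resulting local relation for $F_0$ is also one for $F_1$. Hence $F_0$ has period $v_\infty-u_\infty$.

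By Hurwitz's theorem there is $v'\to v_\infty$ with $f^{l-1}(v')=f^{l-1}(u)$. Then $f^l(v')=f^l(v)$, so $v'=v$ by local injectivity. This contradicts the choice of $l$.

**(b)** *Let $u,u'$ be bounded and $k\ge k'$. Suppose $f^k$ is univalent on $D(u,L-1)$ and $f^{k'}$ is univalent on $D(u',L-1)$. If $f^k(u)=f^{k'}(u')$, then $f^{k-k'}(u)=u'$.*

By Koebe's theorem, both maps are nearly affine on the concentric disks of radius $4$. They send $\tau u$ and $\tau u'$ to the same point. Hence $f^{k'}(\tau^{-1}u')=f^k(u'')$ for some $u''\in D(u,2)$. Applying $h$ gives $f^k(\tau u'')=f^k(u)$, so $u''=\tau^{-1}u$. If $k'\ge1$, applying $f^{p-1}$ instead now gives $f^{k'-1}(u')=f^{k-1}(u)$. Repeat.

### Step 2. The gaps between the times $n_j$ grow rapidly

Put $\Delta_j=n_j-n_{j+1}$. Since $\tau D_j\subset D_{j+1}$, we have $\Delta_j\ge p$. We claim that
$$\Delta_{j+1}/\Delta_j\to\infty\qquad(j\ge1).\tag{4.2}$$

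The image disks with $n_{j+1}<k\le n_j$ have bounded multiplicity. Otherwise (3.1) and Step 1(b) give $f^{l-k}\to\mathrm{id}$ uniformly on $D(K)$, contrary to (4.1).

If $\Delta_{j+1}=O(\Delta_j)$, apply Lemma 6 to these disks and to $P_{n_j-n_{j+2}}$. By Lemma 4 with $m=n_{j+2}$, one of these maps $f^k$ has a limit on $D_{j+2}$. By Step 1(a), it is univalent on $D_{j+1}$. This contradicts $k>n_{j+1}$.

### Step 3. Univalence is lost at many different heights

There is $x_j\in J\cap D(3jL+20)$ with
$$n_{j+1}\le t_j:=t(x_j)\le n_j.$$
The first inequality is automatic. If the second failed for all such points, $f^{n_j+1}$ would have a locally injective limit on $D(3jL+10)$, by Lemma 3(a). Step 1(a) would then make it univalent on $D_j$.

We can transport univalence by translations. Suppose $\theta$ is a fixed word in iterates tending to translations and their local inverses. Let $e$ be its total exponent and $\ell$ the sum of the absolute values of its exponents. Then $f^n=f^{n-e}\circ\theta$ for $n\ge\ell$. Consequently,
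$$t(x)\ge n_j-\ell\quad\text{whenever }D(x,L)\subset\theta(D_j).\tag{4.3}$$

If $j\ge3$ and $|\operatorname{Im}x_j|\le3(j-2)L$, then (4.3), applied to a power of $\tau$, gives $t_j\ge n_{j-1}-O(p)>n_j$. This is false. So the imaginary parts of $x_3,x_6,x_9,\dots$ differ from each other by at least $1$.

We also have:

**(4.4)** If $q=O(\Delta_j)$ for some $j$, and $f^q\to x+\beta$ on $\mathbb C$, then $\beta$ is real.

Otherwise, for a fixed large $l\ge j$, every disk of radius $L$ lies well inside a translate of $D_l$ by the lattice $\mathbb Z+\beta\mathbb Z$. Then (4.3) gives $n_{l+2}\ge t_{l+2}\ge n_l-O(p+q)$, contradicting (4.2).

### Step 4. An upper bound for the total distortion

Fix a large integer $N$, and then a much larger integer $j_*$. Consider the *cells*
$$f^k\bigl(D(x_j,\delta/4)\bigr),\qquad j=3,6,\dots,3N,\qquad n_{j_*}-p<k\le t_j.$$

These cells are pairwise disjoint. By Step 1(b), an intersection of two of them gives $f^q(u)=u'$, with $u,u'$ in the starting disks and $1\le q=O(\Delta_{j_*})$. By (4.2), $q\le n_l$ for every fixed $l$. By Lemma 3(c), $f^q$ tends to a translation, and by (4.4) this translation is real. So the two starting disks coincide, and the translation has size at most $\delta/2$. This contradicts (4.1).

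For each cell put
$$w=f^k(x_j),\qquad s=\operatorname{dist}(w,h(w)),\qquad R=R(w).$$
By Koebe's theorem and the relation $h\circ f^k=f^k\circ\tau$, the cell contains $B(w,\delta s/10)$, and we have $R\ge s$ and $1/2\le\|h'(w)\|\le2$.

Among the disks $B(w,R)$, choose a maximal subfamily in which no two are neighbours. By Lemmas 5 and 7 it has $O(p)$ members. By disjointness and comparison of areas, the neighbours of any one member contribute $O(\delta^{-2})$ to $\sum(s/R)^2$. Therefore
$$\sum_{\text{cells}}(s/R)^2\le C(f,\delta)\,p,\tag{4.5}$$
with a constant independent of $N$.

### Step 5. A lower bound

There are $\varepsilon\in(0,2/L^2)$ and $C$, depending only on $L$, with the following property. If a cell satisfies $s/R\le\varepsilon$, and $|Sf^k|\le\varepsilon$ on $D(x_j,L)$, then
$$|Sf^{k+p}-Sf^k|\le C(s/R)^2\quad\text{on }D(x_j,L).\tag{4.6}$$

To see this, use the target chart of centre $w$ and scale $s$. As $\varepsilon\to0$ and $\tau\to x+1$, the map $f^k$ approaches a Möbius map $M$ on the closed disk. By Koebe's theorem, $h$ approaches an affine map $\Lambda$. The relation $M(x+1)=\Lambda(M(x))$ forces $M(\infty)=\infty$. So for small $\varepsilon$, both $f^k$ and its derivative are bounded on $D(x_j,L)$. Now (4.6) follows from the chain rule, since $Sh=O((s/R)^2)$ in this chart by (F3).

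By (F3), we may choose $j_*$ so large that $|Sf^k|\le\varepsilon/2$ on all $N$ disks $D(x_j,L)$ whenever $k\le n_{j_*}$.

Fix $j$ and a residue class of $k$ modulo $p$. Suppose the corresponding cells contributed less than $\eta=\min(\varepsilon^2,\varepsilon/(2C))$ to (4.5). Then (4.6) would keep $|Sf^k|\le\varepsilon$ up to and including the first $k>t_j$ in the class. By (F3), that iterate would be univalent on $D(x_j,L)$, contrary to the definition of $t_j$.

So the sum in (4.5) is at least $N\eta p$. For large $N$ this is a contradiction. ∎

## 5. No iterate is close to the identity

A *return* of a chart is a time $q\ge1$ such that $f^q$ is univalent on $D(4)$ and $|f^q(x)-x|\le1/10$ on $D(2)$.

**Lemma 9.** *Let $q$ be the first return of a flat frame.*

(a) *The image disks with $0\le k<2q$ have bounded multiplicity, and $f^q$ tends to a real-affine map on $\mathbb C$.*

(b) *Suppose also that $f^p\to x+1$ on $\mathbb C$ for some $p$, and that $b=f^q(0)\ne0$. Then $(f^q-\mathrm{id})/b\to1$ on $\mathbb C$.*

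*Proof.* (a) By Lemma 3, $f^q$ tends to a real-affine map on $D(4)$, whose image contains $D(3)$. Suppose $f^k$ and $f^l$, with $k<l<q$, had the same limit $F$ on $D(4)$. Then $f^{l-k}$ would tend to the identity on $F(D(4))$. Conjugating by $f^{q-k}$ gives $f^{l-k}\to\mathrm{id}$ on $D(3)$, so $l-k$ would be an earlier return.

By (3.1), the first $q$ image disks have bounded multiplicity. The next $q$ are comparable to them in size and position. By Lemmas 6 and 4 (with $m=0$), some $f^k$ with $q\le k<2q$ has a limit on $\mathbb C$. By Lemma 1, so does $f^q$.

(b) Put $H=f^q$ and $g=H-\mathrm{id}$. The limit of $H$ commutes with $x+1$, so it is a translation. We may therefore assume that $b\to0$, so that $g\to0$ on $\mathbb C$. Put $M(r)=\max_{|x|=r}|g(x)|$.

*Claim: $M(r)/M(1)$ is bounded for every fixed $r>1$.*

Suppose not. Let $\nu(u)$ be the right derivative of the convex function $\log M(e^u)$, so that $\nu(\log r)\to\infty$. Starting from $\log r$, iterate $u\mapsto u+\nu(u)^{-1/2}$ until $\nu$ fails to double. This stops within distance $o(1)$ and gives an interval of length $\nu_0^{-1/2}$ on which $\nu_0\le\nu\le2\nu_0$, with $\nu_0\to\infty$.

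Divide this interval into $\lfloor\nu_0^{1/4}\rfloor$ equal parts. On one of them $\nu$ varies by $o(\nu_0)$. Let $u$ be its midpoint, put $\nu=\nu(u)$, and let $|g|$ attain $M(e^u)$ at $a$. For bounded $w$,
$$|g(ae^{w/\nu})/g(a)|\le\exp(\operatorname{Re}w+o(1)).$$
By the maximum principle this quotient tends to $e^w$. In the coordinate $w$ given by $x=a+aw/\nu$, we thus have
$$H(w)=w+\eta e^w(1+o(1)),$$
where $\eta\to0$ because $g'\to0$. After a bounded imaginary translation of $w$, we may assume $\eta>0$.

The iterates of $H$ approximate the flow of $\dot w=e^w$, which is $e^{-w}\mapsto e^{-w}-t$. Put $m=\lfloor1/\eta\rfloor$ and $w_l=(2l+1)\pi\sqrt{-1}$ for fixed $l\in\mathbb Z$. On a small disk in $D(w_l,1/2)$, an inverse branch of $H^m$ tends to $-\log(e^{-w}+1)$. This function has a logarithmic singularity at $w_l$. So the inverse branches cannot extend univalently to $D(w_l,1/2)$, and this disk meets $P_{mq}$.

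Forward trajectories from this disk stay well inside $D(w_l,2)$ up to time $1$. Hence each $D(w_l,2)$ contains a point $f^k(c)$, with $c$ critical and $mq<k\le mq+q$.

Enlarge the scale of $w$ by a factor tending to infinity slowly. In the new frame these points accumulate on a whole line. Each $f^k$ with $0\le k<q$ is asymptotically affine on the new frame. Its $q$ image disks have bounded multiplicity, by (a) and Koebe's theorem. In every one of them, the set
$$\{f^k(c):c\text{ critical},\ mq<k\le mq+2q\}$$
accumulates on a line. This set has $O(q)$ points, contradicting Lemma 6. The claim follows.

Thus $g/M(1)$ tends to a nonzero entire function $\xi$. For small $t>0$, the iterates $H^{\lfloor t/M(1)\rfloor}$ converge on a disk to the time-$t$ map of $\xi$. These maps are affine by Lemma 3(b), so $\xi$ is affine. Commutation with $f^p$ gives $\xi(x+1)=\xi(x)$. Hence $\xi$ is constant, which proves (b). ∎

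The next lemma is a Poincaré–Bendixson argument.

**Lemma 10.** *In the setting of Lemma 9(b), suppose the frame $\chi'(x)=\chi(bx)$ is also flat. Let $0<r<q$ be any time such that $\tau=f^r\to x+\beta$ on $\mathbb C$. Put*
$$H=f^q,\qquad \Phi(x)=\int_0^x\frac{d\zeta}{H(\zeta)-\zeta},\qquad\omega=\Phi(\tau(0)).$$
*Then, on compact sets,*
$$b\Phi\to\mathrm{id},\qquad\Phi\circ H=\Phi+1+o(|b|),\qquad\Phi\circ\tau=\Phi+\omega+o(1).\tag{5.1}$$
*Moreover $\operatorname{Im}\omega\to0$. In particular, $\arg(\beta/b)\to0$ modulo $\pi$.*

*Proof.* Minimality of $q$ gives $\beta\ne0$. For $g=H-\mathrm{id}$ we have $g/b\to1$, so $g'=o(|b|)$. Commutation gives $g\circ\tau=\tau'g\,(1+o(|b|))$. These estimates imply (5.1).

Suppose $|\operatorname{Im}\omega|\ge c>0$. We construct two $1$-cycles on the sphere with nonzero intersection number.

*The first cycle.* In $\chi'$ we have $H\to x+1$. By Proposition 8, there is $n\ge1$ with $f^n\to\mathrm{id}$ in $\chi'$. Write $n=mq+k$ with $0\le k<q$.

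We have $m|b|>1/20$. Otherwise Lemma 3(c) shows that $f^k$ tends in $\chi$ to a translation of size at most $1/20$. Then $k=0$ by minimality of $q$, and (5.1) gives $m=0$, which is absurd. Replacing $n$ by a slowly growing multiple, we may thus assume $n|b|/q\to\infty$.

Put $y_l=f^l(\chi(0))$, and let $Z'$ be the sum of the oriented geodesic segments
$$[y_l,\ y_{(l+q)\bmod n}],\qquad0\le l<n.$$
This is a cycle. Call a segment *ordinary* if $l+q<n$, and *closing* otherwise.

Each $f^l$ with $l<n$ is asymptotically affine on $\chi'$. In that coordinate, the $l$-th segment joins $f^l(0)$ to $f^l(1+o(1))$. So at each point $w$ of the segment, the displacement from $w$ to $H(w)$ has asymptotically the same length and direction as the segment.

*The second cycle.* Let $\theta\in(0,1)$ be a constant to be chosen, and put $x_0=\Phi^{-1}(\theta/|b|-\omega/2)$. Let $\alpha_k$ be the arc, straight in the coordinate $\Phi$, that joins $x_0$ to $\tau(x_0)$ if $0\le k<q-r$, and to $H^{-1}\tau(x_0)$ if $q-r\le k<q$. The arc $f^k(\alpha_k)$ joins $f^k(x_0)$ to $f^{(k+r)\bmod q}(x_0)$. Hence
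$$Z=\sum_{k=0}^{q-1}f^k(\alpha_k)$$
is a cycle.

*Signs of the crossings.* Examine $f^k(\alpha_k)$ in the coordinate $\Phi\circ f^{-k}$. Its direction is $\omega+o(1)$ or $\omega-1+o(1)$. Since $\omega=O(1/|b|)$, it makes an angle of at least $c'|b|$ with the real axis, and always points into the same half-plane.

By the description of the displacement, a segment of $Z'$ meeting this arc has length and direction $1+o(1)$ in this coordinate. If it is ordinary, its endpoints differ by $1+o(|b|)$, by (5.1). Its tangent also turns by only $o(|b|)$, because $f^k$ is asymptotically affine on $\chi$ and $b\Phi\to\mathrm{id}$. Thus all ordinary segments cross $Z$ transversally and with the same sign. If $b$ is bounded away from zero, so do the closing segments.

If $b\to0$, we choose $\theta$ so that the closing segments miss $Z$. A closing segment ends at a point $y_l$ with $l<q$. If it meets $f^k(\alpha_k)$, then $y_l=f^k(x)$ with $x$ bounded, and $H(x)=y_{q+l-k}$.

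Only boundedly many points $y_j$ with $j<2q$ lie in a given bounded part of $\chi$. Indeed, for such $j$ the relation $f^j(\tau(0))=\tau(y_j)$ makes the $j$-th image disk comparable to the scale of $\chi$, and Lemma 9(a) applies. So there are boundedly many possibilities for $x$, independent of $\theta$.

Now use the coordinates $(|b|\operatorname{Re}\Phi,\ \operatorname{Im}\Phi/\operatorname{Im}\omega)$. The possible closing segments shrink to finitely many points or escape to infinity. The arcs $\alpha_k$ tend to a nonhorizontal segment with midpoint $(\theta,0)$. All but finitely many values of $\theta$ make this segment avoid those points.

Finally, the ordinary segments through $y_0,y_q,y_{2q},\dots$ follow the real $\Phi$-axis to within $o(1)$, from $0$ past $2/|b|$. They therefore cross $\alpha_0$. After a small perturbation into general position, $Z$ and $Z'$ intersect, and all their intersections have the same sign. This is impossible on the sphere. ∎

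**Proposition 11.** *There is no flat frame in which $f^p\to\mathrm{id}$ on $\mathbb C$ with $p\ge1$.*

*Proof.* Suppose there is.

*Choice of a base point.* By (F2), the set $\{|\mu|=1\}$ splits into finitely many ergodic completely invariant pieces. The set of accumulation points of the forward orbit is almost everywhere constant on each piece. Hence almost every recurrent point of $\{|\mu|=1\}$ is a Lebesgue density point of its own orbit closure.

By the Hardy–Littlewood maximal inequality, we can choose $y\in D(1)$ such that every frame centred at $y$, of scale at most that of the given frame, is flat. There is a set of positive measure of such choices. So we may also require that $y$ is not periodic and that, if recurrent, it is a density point of its orbit closure.

*Successive returns.* Put $p_1=p$. Given $p_j$, let $\chi_j$ be the chart centred at $y$ with $\chi_j(1)=f^{p_j}(y)$. Let $p_{j+1}$ be its first return, if one exists. Then
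$$\chi_{j+1}(x)=\chi_j(b_jx),\qquad 0<|b_j|\le1/10.$$
The index $j$ may now depend on $i$, so the following estimates are uniform in $j$.

Let $\lambda_j$ be the derivative of $f^{p_j}$ at $0$ in these charts. By Lemma 9(a), or by hypothesis when $j=1$, the map $f^{p_j}$ is asymptotic in $\chi_j$ to $\lambda_jx+1$. Commutation with $f^{p_{j+1}}$ gives
$$\lambda_{j+1}-1=b_j(\lambda_j-1)+o(1).$$
Since $\lambda_1\to1$, all the $\lambda_j$ tend uniformly to $1$. So $f^{p_j}\to x+1$ in $\chi_j$. By Proposition 8, for large $i$ the construction never stops. In particular $y$ is recurrent.

For $j\ge2$ we have $p_{j+1}>p_j$. Otherwise, by Lemma 3(c), $f^{p_{j+1}}$ tends in $\chi_{j-1}$ to a translation of size at most $1/100$. Minimality then gives $p_{j+1}=p_j$, contrary to $|b_j|\le1/10$.

*Growth of the return times.* Apply Lemma 10 in $\chi_j$, for $j\ge2$, with $r=p_j$ and $q=p_{j+1}$. It gives $b_j\omega\to1$ and $\operatorname{Im}\omega\to0$, so
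$$\operatorname{Im}b_j=o(|b_j|).\tag{5.2}$$

By Dirichlet's theorem, choose integers $1\le a\le20$ and $m$ with $|a\operatorname{Re}\omega-m|\le1/20$. Then $9a\le|m|\le21/|b_j|$. By (5.1), the map $H^{-m}\tau^a$ tends in $\chi_{j+1}$ to a translation of size at most $1/20$. Either it or its inverse equals $f^e$, where $e=|ap_j-mp_{j+1}|>0$. So $e$ is a return of $\chi_{j+1}$, and
$$p_{j+2}\le23\,p_{j+1}/|b_j|.\tag{5.3}$$

*Confinement of the orbit.* Take $j\ge2$. By (5.3), every $n\ge0$ has a finite greedy expansion
$$n=k+\sum_{l\ge j}m_lp_{l+1},\qquad0\le k<p_{j+1},\qquad0\le m_l\le23/|b_l|.$$
By Lemma 9(b) and (5.2), the map $f^{m_lp_{l+1}}$, written in $\chi_l$, is uniformly $o(1)$-close on $D(30)$ to a real translation of size at most $23$.

Apply these maps to $y$ in decreasing order of $l$. Let $x_l$ be the resulting position in $\chi_l$. By induction,
$$|x_l|\le30,\qquad|\operatorname{Im}x_l|\le\tfrac1{10}|\operatorname{Im}x_{l+1}|+o(1).$$
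Therefore every point of the orbit of $y$ has the following form in $\chi_j$:
$$f^k(x),\qquad0\le k<p_{j+1},\quad|x|\le30,\quad\operatorname{Im}x=o(1).\tag{5.4}$$

But $y$ is a density point of its orbit closure. So we can choose $j=j(i)$ such that, in $\chi_j$, some orbit point tends to $\sqrt{-1}$. Write this point as in (5.4). By Lemma 3(c), $f^k\to x+\beta$ with $\operatorname{Im}\beta=1$, and in particular $k>0$. Lemma 10 with $r=k$ gives $\arg(\beta/b_j)\to0$ modulo $\pi$. This contradicts (5.2). ∎

## 6. Proof of the Theorem

Choose a Lebesgue point $z$ of $\mu$ with $|\mu(z)|=1$ whose orbit contains no critical point. Put $z_k=f^k(z)$. Let $\chi_j$ be a chart of centre $z$ and scale $2^{-j}$. Any sequence of these charts with $j\to\infty$ is flat, after passing to a subsequence.

Let $n_j$ be the last time at which $f^n$ has valence at most $2$ on $\chi_j(D(1))$. These times are finite and nondecreasing, and they tend to infinity. Call $(n_j,n_{j+1}]$ the *$j$-th block*, and let $T_j=n_{j+1}-n_j$ be its length. For $k$ in this block, let $B(z_k,s_k)$ be the $k$-th image disk of $\chi_j$, and let $\psi_k$ be its chart.

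The disks belonging to one block have multiplicity bounded independently of $j$. Otherwise (3.1) gives $k<l$ with a common limit $F$ on $D(1/2)$. Then $f^{l-k}$ tends to the identity on the image of $F$. Zooming in slowly at the image of a noncritical point produces a flat frame that contradicts Proposition 11.

### Step 1. Long blocks give entire limits

Choose a sequence $j^*\to\infty$ such that $T=T_{j^*}\ge1$ and $T_j=O(T)$ uniformly for $j\le j^*$. If the block lengths are bounded, any nonempty blocks will do. Otherwise take blocks of record length, so that $T\to\infty$.

Fix an integer $m$ with $2^{m-2}>2d^{2d}$. Call a block $j\le j^*$ *long* if $T_j\ge T/(20m)$.

For a sequence of long blocks with $j\to\infty$, apply Lemma 6 to the disks of the second half of the block and to the sets $S_l=P_{n_{j+1}-n_{j-l}}$. Let $k$ be the chosen time. The map $f^{n_{j-l}}$ has valence at most $2$ on $D(2^l)$, so it has a limit there. By Lemma 4, $f^k$ has a limit on every $D(2^l)$, hence on $\mathbb C$. By Lemma 1, so does every earlier iterate.

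Call a sequence of times $k$ *good* if $f^k$ has a limit on $\mathbb C$, from the chart of its own block to $\psi_k$. We have shown that times in the first half of a long block are good. So are times in a bounded number of blocks preceding it.

### Step 2. The limits are exponentials or cosines

Let $F$ be the limit at a good time. By Lemma 3(b), the real-affine maps $\sigma$ with $F\circ\sigma=F$ act transitively on generic fibres. They form a discrete group. Since $F$ is entire and nonconstant, this group contains no map with multiplier other than $\pm1$, and no lattice of rank two. Up to affine changes of source and target, $F$ is therefore $x$, $x^2$, $e^x$ or $\cos x$.

Counted with multiplicity, $F$ has valence at least $3$ on $\overline{D(1)}$ and at most $2$ on $D(1/2)$. So, up to an affine change of target,
$$F=\exp(ax+b)\quad\text{or}\quad F=\cos(ax+b),$$
with a primitive period of modulus between $1/2$ and $2$. Call the point $0$ of this normalized target the *middle point*. Since $F''=\pm a^2F$ and $|a|\ge\pi$, Cauchy's estimate on $D(1/4)$ places the middle point within $32/\pi^2<4$ of the origin in $\psi_k$.

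Call $k$ a *hit* of a critical point $c$ if $\operatorname{dist}(z_k,c)\le4s_k$.

**(6.1)** If $k$ is good and a critical point $c$ has bounded position in $\psi_k$, then $k$ is a hit of $c$. Moreover, passing from $f^k$ to $f^{k+1}$ divides the period by at least $2$.

Indeed, $f^{k+1}$ has the limit $(F-c)^e$, where $e\ge2$ is the local degree and $c$ denotes the limiting position. By Lemma 3(b), rotation by $2\pi/e$ about $c$ preserves, up to a scalar, the differential $dw^2/w^2$ or $dw^2/(w^2-1)$. It therefore preserves the poles, so $c$ is the middle point. Both assertions follow.

**(6.2)** If $f^{n_j+1}$ has a limit on $\mathbb C$ in $\chi_j$, then the blocks $j-m,\dots,j-1$ contain two hits of the same critical point.

Indeed, this limit has a period of modulus at most $2$. So on $D(2^{m-1})$, the valence grows from at most $2$ at time $n_{j-m}$ to at least $2^{m-2}$ at time $n_j+1$. Each step multiplies it by at most $d$. Hence $f$ is non-injective on $f^k(D(2^{m-1}))$ for at least $2d$ times $k\in(n_{j-m},n_j]$. These times are good by Lemma 1. At each of them some critical point has bounded position in $\psi_k$, so each is a hit. There are at most $2d-2$ critical points, which proves (6.2).

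If the block lengths are bounded, (6.2) with $j=j^*$ gives hits $k$ and $k+p$ of a critical point $c$, with $p$ bounded. In the limit, $c$ is periodic and lies in $J$, which is impossible. So assume $T\to\infty$.

### Step 3. Hits must repeat

Within a block the period stays between $1/2$ and $2$. By (6.1), the first half of block $j^*$ contains at most two hits. It therefore contains an interval $I$ of length at least $T/7$ with no hit.

A *pair* will mean two hits $k<k+p$ of the same critical point, both before $I$, with $p\le T/20$.

Starting at $j^*$, move repeatedly to a long block among the preceding $m$ blocks, for as long as one exists. Let $j_0$ be the block where this stops. Since $T\to\infty$, we have $j_0\to\infty$. By Step 1, all times from block $j_0-m$ to the end of $I$ are good, and (6.2) applies for $j_0\le j\le j^*$. The $m$ blocks before $j_0$ have total length less than $T/20$, so they contain a pair.

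Choose a pair $k,k+p$ with $k$ as large as possible, and let $c$ be its critical point. The time $k+2p$ comes before the end of $I$.

The interval $[k,k+2p]$ spans a bounded range of block indices. Otherwise it contains, after $k$, three disjoint runs of $m$ consecutive blocks. One of these has total length at most $T/20$, and by (6.2) it contains a later pair.

Consequently $f^k$, $f^{k+p}$ and $f^{k+2p}$ have exponential or cosine limits in a common source frame. The image of each limit omits at most one point. By Lemma 1, $f^p$ therefore has a limit $Q_1$ on $\mathbb C$ from $\psi_k$ to $\psi_{k+p}$, and a limit $Q_2$ on $\mathbb C$ from $\psi_{k+p}$ to $\psi_{k+2p}$.

The symmetry group of the limit of $f^k$ has finite index in that of the limit of $f^{k+p}$. So $Q_1$ is a polynomial, and in particular it is surjective. Thus there is a point $c'$, of bounded position in $\psi_k$, with $f^p(c')=c$.

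If $s_{k+p}/s_k\to0$, then $f^p$ maps $B(c,5s_k)$ into $B(c,s_k)$. This puts $z_k$ in the Fatou set, which is false. Hence $s_k=O(s_{k+p})$, and $c'$ also has bounded position in $\psi_{k+p}$. By the convergence to $Q_2$, the point $c=f^p(c')$ has bounded position in $\psi_{k+2p}$.

By (6.1), the time $k+2p$ is a hit of $c$. It cannot lie in $I$, so it comes before $I$. Then $k+p,\ k+2p$ is a later pair, contradicting the choice of $k$. This proves the Theorem. ∎
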